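# Threshold saturation in multi-species mixed $p$-spin models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that spatial coupling closes the gap between the Parisi formula and the performance of efficient algorithms. Take any convex multi-species mixed $p$-spin model, spherical or Ising. Place a copy of its spins at each site of a torus, and spread the interactions over a window of sites. This leaves the free energy unchanged at every temperature. Yet once the window is wide and the torus much wider, linear-time algorithms come within $\varepsilon N$ of the ground state energy and sample the Gibbs measure to within relative entropy $\varepsilon N$, whatever the type of replica symmetry breaking. The proof turns the optimality condition for the Parisi functional into the condition for a front to travel around the torus.

**Contents.** 1. Introduction. 2. Properties of the Parisi functional. 3. Upper bound. 4. Lower bound part I: propagation of the front. 5. Lower bound part II: the algorithm.

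## 1. Introduction

The Parisi formula gives the free energy of a mean-field spin glass, and with it the ground state energy [Gu03, Ta06]. It was extended to models with several species of spins by Panchenko [Pa15] in the Ising case and by Bates and Sohn [BS22] in the spherical case. The formula tells us how good the best configurations are, but not how to find them.

The best known algorithms reach a second value, the algorithmic threshold [Su21, Mo19, AMS21, HS24]. In the settings of [HS25, HS23a], no algorithm that is Lipschitz in the disorder does better. The two values can be far apart. In the spherical pure $p$-spin model, the ground state energy grows like $\sqrt{\log p}$ [ABC13], while the algorithmic threshold is $2\sqrt{(p-1)/p}$.

This paper shows that the gap depends on the geometry of the interactions and is not determined by the thermodynamics. To each convex multi-species model we associate its spatially coupled versions, which are again multi-species models and have the same free energy (Proposition 1.1). We prove that they can be sampled (Theorem 1.2) and optimized (Theorem 1.3) in linear time, with an error that vanishes as the coupling window widens. In coding theory this phenomenon is called threshold saturation. To our knowledge, it has not previously been proved for a spin glass with broken replica symmetry.

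### 1.1. Definitions

Let $\mathscr S$ be a finite set of species. For each $n$, write $n=\sum_{s\in\mathscr S}n_s$, where

$$n_s/n\to\lambda^s>0.\tag{H1}$$

The *base model* is specified by external fields $(h_s)_{s\in\mathscr S}$ and a polynomial

$$\xi(\mathbf q)=\sum_{p=2}^P\sum_{\mathbf s\in\mathscr S^p}c_{\mathbf s}\,q^{s_1}\cdots q^{s_p},\qquad c_{\mathbf s}\ge0,\tag{H2}$$

which depends on each of its variables. We assume that

$$\xi\text{ is convex on }[0,\infty)^{\mathscr S}.\tag{H3}$$

This is automatic for one species. For spherical spins, convexity on $[0,1]^{\mathscr S}$ is enough. Following [BS22], set

$$\xi^s=\frac1{\lambda^s}\frac{\partial\xi}{\partial q^s},\qquad \boldsymbol\xi=(\xi^s)_{s\in\mathscr S},\qquad \theta(\mathbf q)=\mathbf q\cdot\nabla\xi(\mathbf q)-\xi(\mathbf q).$$

We also write $\mathbf a=\boldsymbol\xi(\mathbf 1)$, $\langle\mathbf u,\mathbf v\rangle_\lambda=\sum_s\lambda^su^sv^s$, and $\bar a=\langle\mathbf 1,\mathbf a\rangle_\lambda$. Boldface vectors are compared coordinatewise.

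Now fix a torus $\Lambda=(\mathbb Z/L\mathbb Z)^d$ and a probability vector $w$ on $\{0,\dots,r\}^d$, where $r<L$. The spread of $w$ is measured by

$$\delta=\max_{\ell}\sum_{j:\,j_1=\ell}w(j).$$

For the uniform window, $\delta=1/(r+1)$.

Each site $x\in\Lambda$ carries a *block* $\mathcal I^s_x$ of $n_s$ spins of each species $s$. Thus there are $N=n|\Lambda|$ spins in total. The overlap $\mathbf R=(\mathbf R_x)_{x\in\Lambda}$ has coordinates

$$R^s_x(\sigma,\sigma')=\frac1{n_s}\sum_{i\in\mathcal I_x^s}\sigma_i\sigma_i'.$$

The configuration space $\Sigma_N$ is $\{-1,1\}^N$ in the *Ising case* and $\{\sigma\in\mathbb R^N: R^s_x(\sigma,\sigma)=1\text{ for all }s,x\}$ in the *spherical case*. Let $\pi_N$ be the uniform probability measure on $\Sigma_N$.

If $i$ belongs to the block with species $s(i)$ and site $x(i)$, the *coupled Hamiltonian* is

$$H_N(\sigma)=\sqrt n\sum_{z\in\Lambda}\sum_{p=2}^P\sum_{i_1,\dots,i_p}g_{z,i_1,\dots,i_p}\sqrt{c_{s(i_1),\dots,s(i_p)}}\prod_{l=1}^p\sqrt{\frac{w(x(i_l)-z)}{n_{s(i_l)}}}\,\sigma_{i_l},$$

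where the $g$'s are independent standard Gaussians. Its covariance is

$$\mathbb E[H_N(\sigma)H_N(\sigma')]=n\sum_{z\in\Lambda}\xi\Big(\sum_jw(j)\,\mathbf R_{z+j}(\sigma,\sigma')\Big).\tag{1.1}$$

With $H^h_N(\sigma)=H_N(\sigma)+\sum_ih_{s(i)}\sigma_i$, the partition function and Gibbs measure are

$$Z_N=\int e^{H_N^h}\,d\pi_N,\qquad dG_N=Z_N^{-1}e^{H_N^h}\,d\pi_N.$$

The temperature is absorbed into $(\xi,h)$. The case $L=1$ is the base model itself. All limits are taken as $n\to\infty$, with $\Lambda$ and $w$ fixed.

### 1.2. Main results: algorithms that attain the Parisi formula

#### 1.2.1. The Parisi functional

Fix $a>0$ and $h\in\mathbb R$. For a probability measure $\mu$ on $[0,a]$, write $\mu(\tau)=\mu([0,\tau])$. In the Ising case, let $\varphi(\mu)=\Phi(0,h)$, where

$$\partial_\tau\Phi+\tfrac12\big(\partial_{yy}\Phi+\mu(\tau)(\partial_y\Phi)^2\big)=0,\qquad\Phi(a,y)=\log\cosh y.\tag{1.2}$$

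In the spherical case, let $D(\tau)=\int_\tau^a\mu(t)\,dt$ and

$$\varphi(\mu)=\inf_{b>D(0)}\frac12\Big[b-1-\log b+\frac{h^2}{b-D(0)}+\int_0^a\frac{d\tau}{b-D(\tau)}\Big].\tag{1.3}$$

Let $\varphi_s$ denote $\varphi$ with $(a,h)=(a^s,h_s)$. For a probability measure $\nu$ on $[0,1]^{\mathscr S}$, define

$$\mathscr P(\nu)=\sum_s\lambda^s\varphi_s\big(\nu\circ(\xi^s)^{-1}\big)-\frac12\int\big(\theta(\mathbf 1)-\theta(\mathbf q)\big)\,\nu(d\mathbf q).$$

Call $\nu$ *synchronized* if its support is totally ordered. Let $\mathscr P_*$ be the infimum of $\mathscr P$ over synchronized measures.

**Theorem A** (Parisi formula). *Under (H1)–(H3), the base model satisfies $n^{-1}\mathbb E\log Z_n\to\mathscr P_*$.*

The spherical case is [BS22, Thm. 1.3 and Rmk. 1.4]. The admissible pairs used there parametrize synchronized measures, and (1.3) is their functional written in the variable $\tau=\xi^s(\mathbf q)$. For the Ising case, see [Pa15], [Ch24, Prop. 6.1] and [CIM25, Thm. 1.1].

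#### 1.2.2. Statements

Let $\mathrm{GS}$ be the limit of $n^{-1}\mathbb E\max H_n^h$ in the base model. First, coupling does not change the statics.

**Proposition 1.1.** *Assume (H1)–(H3). For every $\Lambda$ and $w$, we have $N^{-1}\mathbb E\log Z_N\to\mathscr P_*$, and $N^{-1}\max_{\Sigma_N}H_N^h\to\mathrm{GS}$ in probability.*

We call a randomized algorithm *linear-time* if it evaluates $\nabla H_N$ a bounded number of times and performs $O(N)$ other operations. An operation is a step of real arithmetic, the draw of a scalar random variable, or a call to one of finitely many fixed Borel functions of finitely many real variables. These functions and the implied constants do not depend on $n$.

**Theorem 1.2** (Sampling at every temperature). *Assume (H1)–(H3), with Ising or spherical spins. For every $\Lambda$, $w$ and $\eta>0$, there is a linear-time algorithm whose output has a law $\mathsf Q_N$, given the disorder, that satisfies*

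$$\limsup_{n\to\infty}\frac1N\,\mathbb E\,\mathrm{KL}(\mathsf Q_N\,\|\,G_N)\le\frac{\bar a\,\delta}2+\frac rL\,\mathscr P_*+\eta.\tag{1.4}$$

**Theorem 1.3** (Optimization). *Assume (H1)–(H3), with Ising or spherical spins. For every $\varepsilon>0$ there is $c>0$, depending only on $\varepsilon$ and the base model, with the following property. If $\delta+r/L\le c$, then a linear-time algorithm outputs $\sigma\in\Sigma_N$ such that*

$$\mathbb P\Big(H_N^h(\sigma)\ge\max_{\Sigma_N}H_N^h-\varepsilon N\Big)\to1.$$

*In the Ising case, this holds for any $\Lambda$, $w$ and $\varepsilon>\sqrt{2\bar a\delta\log2}+(r/L)\,\mathrm{GS}$.*

For $d=1$, the error in (1.4) is below $\varepsilon$ for a window of order $\varepsilon^{-1}$ sites on a ring of order $\varepsilon^{-2}$ sites. Each spin then interacts with a positive fraction of all the others. In particular, cutting the ring into pieces does not reduce the problem to small instances.

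**Remark 1.4.** The intermediate scale of the window is essential. If $r=0$, the coupled model consists of independent copies of the base model. If $w$ is uniform on the whole torus, the Hamiltonian is that of the base model with $N$ spins. All three geometries have the same free energy, but at the two extremes the Lipschitz barrier of [HS25, HS23a] applies. We make no claim about algorithms for the base model itself.

**Remark 1.5.** The bound (1.4) controls relative entropy per spin. It does not imply closeness in total variation.

### 1.3. Proof sketch for the attainment of the Parisi formula

Consider one species. Incremental message passing supplies each spin with a Brownian motion $B$, and sets its magnetization to be a martingale $M$ of $B$. Put $f(\tau)=\mathbb EM_\tau^2$. Once the Brownian motions have been revealed up to time $\tau$, one more gradient evaluation extends them to time $\xi'(f(\tau))$. The iteration stalls at the first fixed point, so in the base model the martingale must satisfy the pointwise constraint

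$$f(\xi'(q))\ge q\qquad\text{for all }q.\tag{1.5}$$

This constraint is the source of the algorithmic threshold. The martingale attached to the Parisi minimizer generally violates it. Optimality controls only the integrals

$$\Gamma(q)=\int_q^1\xi''(t)\big(f(\xi'(t))-t\big)\,dt.$$

In the coupled model each site has its own clock. We fix the spins in a slab at random, which advances the clocks nearby and may start a front. The front keeps moving provided an area condition holds, namely that $\Gamma$ exceeds a quantity of order $\delta$. Coupling thus replaces (1.5) by its integrated form.

At positive temperature $\min\Gamma$ is negative. We repair this by rounding each site to actual spins shortly before its clock runs out. Rounding replaces $f$ by $1$, which adds area, and we show that it costs at most half of the added area in free energy. The total cost is therefore $-\frac12\min\Gamma+O(\delta)$. The term $\frac12\min\Gamma$ is exactly the one that appears in the Parisi value, so only $O(\delta)$ is lost. Since each spin is drawn once from a known law, the chain rule bounds the entropy of the output.

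Section 2 extracts the martingales from the Parisi formula, and Section 3 proves Proposition 1.1. Section 4 studies the front. Section 5 constructs the algorithm and completes the proofs.

### 1.4. Related works

The free energy of multi-species models is now known without convexity, for spherical spins [CM26] and for Ising spins [CIM26, BM26]. The algorithmic threshold of multi-species spherical models was determined by Huang and Sellke [HS23a, HS24]. Efficient samplers based on stochastic localization are available in parts of the replica symmetric phase [AMS22, HMP24]. Our incremental scheme descends from the algorithms of Subag [Su21] and Montanari [Mo19], and the rounding step is a form of decimation [MRS07].

The martingale functional in Section 2 is Mourrat's "un-inverted" Parisi formula [Mo23]. Its multi-species version, and the relaxation to unsynchronized measures, are due to Chen, Issa and Mourrat [CIM25]. We prove the form we need for both spin types, but the ideas behind Proposition 2.3 are theirs. Our results give this formula an algorithmic meaning.

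The model (1.1) is a Kac spin glass of the kind whose free energy was studied by Franz and Toninelli [FT04]. Threshold saturation was proved for codes in [KRU11] and for compressed sensing in [DJM13], following [KMSSZ12]. The summation by parts in Section 4 adapts the potential arguments of [KRU15, YJNP14]. Those problems have a planted solution. For problems without one, spatial coupling was investigated in [HMU13, AMV15, AHMU16].

Coupling has also been used to prove replica symmetric formulas [GMU16, BDMKLZ16]. In the same spirit, Remark 5.4 gives a constructive proof of the Parisi lower bound for even Ising models. A different constructive proof for spherical models appears in [HS23b].

## 2. Properties of the Parisi functional

We first treat one species at a time, and then minimize $\mathscr P$. Theorem A is not used in this section.

### 2.1. Strategies

Fix $(a,h)$ and a standard Brownian motion $B$. A *strategy* is a square-integrable martingale $(M_\tau)_{\tau\le a}$ in the filtration of $B$, with $|M_a|\le1$ in the Ising case and $\mathbb EM_a^2<1$ in the spherical case. The function $f(\tau)=\mathbb EM_\tau^2$ is continuous and non-decreasing.

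To *round at time $\tau$* is to draw a spin with conditional mean $M_\tau$. In the Ising case this spin is $\pm1$, and in the spherical case it is Gaussian with conditional variance $1-f(\tau)$. Either way its second moment is $1$.

Let $\pi$ be the uniform law on $\{-1,1\}$ or the standard Gaussian law, respectively. The expected relative entropy of the rounding law with respect to $\pi$ is

$$\mathcal C(\tau)=\mathbb E\,I(M_\tau)\quad\text{(Ising)},\qquad\mathcal C(\tau)=-\tfrac12\log(1-f(\tau))\quad\text{(spherical)},$$

where $I(m)=\frac{1+m}2\log(1+m)+\frac{1-m}2\log(1-m)$. The *value* of rounding at time $\tau$ is

$$\Psi(\tau)=\mathbb E[M_\tau(B_\tau+h)]-\mathcal C(\tau).$$

**Lemma 2.1.** *For every strategy and every $\tau\le a$,*

$$\Psi(a)-\Psi(\tau)\le\frac12\int_\tau^a(1-f(t))\,dt.$$

*Proof.* Write $dM=\alpha\,dB$, so that $\mathbb E[M_\tau(B_\tau+h)]$ has derivative $\mathbb E\alpha_\tau$. We use the inequality $\alpha^2/(2v)\ge\alpha-v/2$ for $v>0$. In the spherical case it gives, almost everywhere,

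$$\mathcal C'=\frac{\mathbb E\alpha^2}{2(1-f)}\ge\mathbb E\alpha-\frac{1-f}2.$$

In the Ising case $I''(m)=1/(1-m^2)$. For $c\in(0,1)$, Itô's formula gives

$$\mathbb EI(cM_a)-\mathbb EI(cM_\tau)=\int_\tau^a\mathbb E\frac{c^2\alpha_t^2}{2(1-c^2M_t^2)}\,dt\ge\int_\tau^a\Big(c\,\mathbb E\alpha_t-\frac{1-c^2f(t)}2\Big)dt.$$

Now let $c\to1$. $\square$

We need the following analytic facts about (1.2). They are the case of a quadratic covariance function in the cited papers, after a linear change of time.

**Theorem B** ([AC15, JT16, Ch17]). *In the Ising case, $\varphi$ is convex and weakly continuous. Given $\mu$, let $dX_\tau=\mu(\tau)\partial_y\Phi(\tau,X_\tau)\,d\tau+dB_\tau$ with $X_0=h$, and set $M_\tau=\partial_y\Phi(\tau,X_\tau)$. Then $M$ is a martingale with $dM=\partial_{yy}\Phi\,dB$ and $\partial_{yy}\Phi>0$. With $f(\tau)=\mathbb EM_\tau^2$, we have*

$$\varphi(\mu)=\mathbb E\log\cosh X_a-\frac12\int_0^a\mu(\tau)f(\tau)\,d\tau,$$

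*and for every probability measure $\tilde\mu$ on $[0,a]$,*

$$\frac{d}{d\epsilon}\varphi\big(\mu+\epsilon(\tilde\mu-\mu)\big)\Big|_{\epsilon=0^+}=\frac12\int_0^a\big(\tilde\mu(\tau)-\mu(\tau)\big)f(\tau)\,d\tau.\tag{2.1}$$

**Lemma 2.2.** *For either spin type, $\varphi$ is weakly continuous. For each $\mu$ there is a strategy such that $f$ is strictly increasing, (2.1) holds, and*

$$\varphi(\tilde\mu)\ge\Psi(a)+\frac12\int_0^a\tilde\mu(\tau)f(\tau)\,d\tau\quad\text{for all }\tilde\mu,\text{ with equality at }\tilde\mu=\mu.\tag{2.2}$$

*In the spherical case, $M$ is an affine function of $B$.*

*Proof.* In the Ising case, take $M$ from Theorem B. Since $M_a=\tanh X_a$, we have $\log\cosh X_a=M_aX_a-I(M_a)$. The martingale property gives

$$\mathbb E[M_aX_a]=\mathbb E[M_a(B_a+h)]+\int_0^a\mu f.$$

This proves equality in (2.2) at $\mu$. The inequality then follows from convexity and (2.1).

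In the spherical case, put $c=b-D(0)$. The bracket in (1.3) is jointly continuous in $(c,\mu)$. Since $b-D(\tau)\le c+\tau$, it is at least $\log(1+a/c)$. It therefore tends to infinity as $c\to0$ or $c\to\infty$, uniformly in $\mu$. Hence $\varphi$ is continuous and the infimum is attained at some $b$. Define

$$\kappa(\tau)=\frac1{b-D(\tau)},\qquad M_\tau=h\kappa(0)+\int_0^\tau\kappa\,dB,$$

so that $f(\tau)=h^2\kappa(0)^2+\int_0^\tau\kappa^2$. Stationarity in $b$ reads $f(a)=1-1/b$, so $M$ is a strategy.

Let $\mathcal E=\mathbb E[M_a(B_a+h)]=h^2\kappa(0)+\int_0^a\kappa$. Then $\Psi(a)=\mathcal E-\frac12\log b$. Integrating by parts and using $D=b-1/\kappa$, we find

$$\int_0^a\mu f=D(0)f(0)+\int_0^aD\kappa^2=bf(a)-\mathcal E=b-1-\mathcal E.$$

Hence $\Psi(a)+\frac12\int\mu f=\frac12(b-1-\log b+\mathcal E)=\varphi(\mu)$.

With $b$ held fixed, the derivative of the objective in (1.3) in the direction $\tilde\mu-\mu$ equals the right side of (2.1). The objective is jointly convex in $(b,\mu)$ and its $b$-derivative vanishes, so we obtain (2.2). Finally, (2.2) bounds the left side of (2.1) from below, and holding $b$ fixed bounds it from above. $\square$

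### 2.2. The optimal strategies

Given a strategy $M^s$ for each $(a^s,h_s)$, with associated functions $f_s$, $\mathcal C_s$ and $\Psi_s$, define

$$\Gamma(\mathbf q)=\sum_s\lambda^s\int_{\xi^s(\mathbf q)}^{a^s}f_s(\tau)\,d\tau-\theta(\mathbf 1)+\theta(\mathbf q),\qquad J=\sum_s\lambda^s\Psi_s(a^s)+\frac12\min_{[0,1]^{\mathscr S}}\Gamma.\tag{2.3}$$

Note that $\min\Gamma\le\Gamma(\mathbf 1)=0$.

**Proposition 2.3.** *There are strategies, each supplied by Lemma 2.2, for which $J=\mathscr P_*$.*

*Proof.* By continuity and compactness, $\mathscr P$ has a minimizer $\nu$ among all probability measures on $[0,1]^{\mathscr S}$. Let $M^s$ be the strategy attached to $\nu\circ(\xi^s)^{-1}$. By the equality in (2.2) and Fubini's theorem,

$$\mathscr P(\nu)=\sum_s\lambda^s\Psi_s(a^s)+\frac12\int\Gamma\,d\nu.$$

By (2.1), the derivative of $\mathscr P$ at $\nu$ toward the point mass at $\mathbf q$ is $\frac12(\Gamma(\mathbf q)-\int\Gamma\,d\nu)$, and this must be nonnegative. Therefore $\int\Gamma\,d\nu=\min\Gamma$, and $J=\mathscr P(\nu)\le\mathscr P_*$.

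It remains to find a synchronized measure with the same value as $\nu$. Let $F_s(\tau)=\int_0^\tau f_s$ and $\mathbf f(\boldsymbol\tau)=(f_s(\tau^s))_s$. Define

$$U(\mathbf q)=\theta(\mathbf q)-\sum_s\lambda^sF_s(\xi^s(\mathbf q)),\qquad W(\boldsymbol\tau)=\sum_s\lambda^s\big[\tau^sf_s(\tau^s)-F_s(\tau^s)\big]-\xi(\mathbf f(\boldsymbol\tau)).$$

Then $U-\Gamma$ is constant. With $\mathbf p=\mathbf f(\boldsymbol\xi(\mathbf q))$, assumption (H3) gives

$$U(\mathbf q)-W(\boldsymbol\xi(\mathbf q))=\xi(\mathbf p)-\xi(\mathbf q)-(\mathbf p-\mathbf q)\cdot\nabla\xi(\mathbf q)\ge0.\tag{2.4}$$

With $\tilde{\boldsymbol\tau}=\boldsymbol\xi(\mathbf f(\boldsymbol\tau))$, convexity of the $F_s$ gives

$$W(\boldsymbol\tau)-U(\mathbf f(\boldsymbol\tau))=\sum_s\lambda^s\big[F_s(\tilde\tau^s)-F_s(\tau^s)-f_s(\tau^s)(\tilde\tau^s-\tau^s)\big]\ge0.\tag{2.5}$$

Since each $f_s$ is strictly increasing, equality in (2.5) forces $\tilde{\boldsymbol\tau}=\boldsymbol\tau$.

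Now let $\mathbf q\sim\nu$ and $\boldsymbol\tau=\boldsymbol\xi(\mathbf q)$. Let $\boldsymbol\tau_\uparrow$ have the same one-dimensional marginals as $\boldsymbol\tau$, with every coordinate a non-decreasing function of a single uniform variable. Put $\mathbf q_\uparrow=\mathbf f(\boldsymbol\tau_\uparrow)$, whose law is synchronized.

Among couplings of given nonnegative random variables, the monotone coupling maximizes the expectation of the product (the Hardy–Littlewood inequality). By (H2), it follows that $\mathbb E\xi(\mathbf q_\uparrow)\ge\mathbb E\xi(\mathbf f(\boldsymbol\tau))$. Together with (2.5) and (2.4), this gives

$$\min U\le\mathbb EU(\mathbf q_\uparrow)\le\mathbb EW(\boldsymbol\tau_\uparrow)\le\mathbb EW(\boldsymbol\tau)\le\mathbb EU(\mathbf q)=\min U.$$

So equality holds throughout, and $\boldsymbol\xi(\mathbf q_\uparrow)=\boldsymbol\tau_\uparrow$ almost surely. In particular $\xi^s(\mathbf q_\uparrow)$ and $\xi^s(\mathbf q)$ have the same law for each $s$. Since $\mathbb EU(\mathbf q_\uparrow)=\mathbb EU(\mathbf q)$, we also get $\mathbb E\theta(\mathbf q_\uparrow)=\mathbb E\theta(\mathbf q)$. Thus $\mathscr P$ takes the same value at $\nu$ and at the law of $\mathbf q_\uparrow$. $\square$

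Call a strategy *finite* if $M_a$ is a Borel function of the values of $B$ on a finite grid, and an affine function in the spherical case. Then each $M_\tau$ is a Borel function of $B_\tau$ and the earlier grid values.

**Corollary 2.4.** *For every $\eta>0$, there are finite strategies with $J\ge\mathscr P_*-\eta$.*

*Proof.* In Proposition 2.3, replace $M^s_{a^s}$ by its conditional expectation given the values of $B$ on a dyadic grid. As the mesh tends to zero, these variables converge in $L^2$. Hence $f_s$ converges uniformly, $\Psi_s(a^s)$ converges, and so does $J$. $\square$

## 3. Upper bound

This section proves Proposition 1.1, which supplies the upper bound on $\log Z_N$ needed for (1.4). For $\mathbf q=(\mathbf q_x)_{x\in\Lambda}$, define

$$\mathbf u_z=\sum_jw(j)\,\mathbf q_{z+j},\qquad\mathcal T(\mathbf q)_x=\sum_jw(j)\,\boldsymbol\xi(\mathbf u_{x-j}).\tag{3.1}$$

We will also use a standard consequence of the net bound on the injective norms of Gaussian tensors. There are random variables $C_N$, with every moment bounded uniformly in $n$, such that

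$$\|\nabla H_N(y)\|\le C_N\sqrt N\,\big(1+\|y\|/\sqrt N\big)^P\qquad\text{for all }y\in\mathbb R^N.\tag{3.2}$$

*Proof of Proposition 1.1.* The coupled model is a multi-species model with species set $\mathscr S\times\Lambda$, proportions $\lambda^s/|\Lambda|$, and covariance function $|\Lambda|^{-1}\sum_z\xi(\mathbf u_z)$. It satisfies (H1)–(H3). Its analogues of $\boldsymbol\xi$ and $\theta$ are $\mathcal T$ and $|\Lambda|^{-1}\sum_z\theta(\mathbf u_z)$. By Theorem A, its free energy converges to the infimum of its Parisi functional $\widetilde{\mathscr P}$ over synchronized measures.

On measures carried by vectors that are constant in $x$, the functional $\widetilde{\mathscr P}$ reduces to $\mathscr P$. So the limit is at most $\mathscr P_*$.

For the reverse inequality, take the strategies of Proposition 2.3. The map $\tau\mapsto\int_\tau^{a^s}f_s$ is concave. By (2.2) and Jensen's inequality, every probability measure $\tilde\nu$ on $[0,1]^{\mathscr S\times\Lambda}$ satisfies

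$$\widetilde{\mathscr P}(\tilde\nu)\ge\sum_s\lambda^s\Psi_s(a^s)+\frac12\int\frac1{|\Lambda|}\sum_z\Gamma(\mathbf u_z)\,\tilde\nu(d\mathbf q)\ge J=\mathscr P_*.$$

Next let $Z_N(\beta)$ and $\mathscr P_*(\beta)$ correspond to $(\beta^2\xi,\beta h)$, and let $E_N=N^{-1}\mathbb E\max H_N^h$. Then

$$E_N-\epsilon(\beta)\le\frac{\mathbb E\log Z_N(\beta)}{\beta N}\le E_N,$$

where $\epsilon(\beta)\to0$ as $\beta\to\infty$, uniformly in $n$. In the Ising case $\epsilon(\beta)=(\log2)/\beta$. In the spherical case, integrate over a product of caps of angular radius $1/\beta$ around the maximizer and use (3.2). It follows that $E_N\to\lim_{\beta\to\infty}\mathscr P_*(\beta)/\beta$ for every $\Lambda$ and $w$. Taking $L=1$ identifies this limit as $\mathrm{GS}$. Gaussian concentration gives convergence in probability. $\square$

## 4. Lower bound part I: propagation of the front

Fix any strategies $(M^s)_{s\in\mathscr S}$ and a number

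$$\gamma>\bar a\delta-\min\Gamma.\tag{4.1}$$

In particular, $\gamma>0$. For $\mathbf 0\le\boldsymbol\tau\le\mathbf a$, define

$$\varrho(\boldsymbol\tau)=\sum_s\lambda^s\int_{\tau^s}^{a^s}(1-f_s),\qquad\bar{\mathbf f}(\boldsymbol\tau)=\begin{cases}\mathbf 1&\text{if }\varrho(\boldsymbol\tau)<\gamma,\\ (f_s(\tau^s))_s&\text{if }\varrho(\boldsymbol\tau)\ge\gamma.\end{cases}$$

The function $\varrho$ is continuous, convex and non-increasing. Hence $\bar{\mathbf f}$ is non-decreasing, and it is continuous along increasing sequences. A site will be rounded as soon as its clock satisfies $\varrho<\gamma$.

The *seed* $\Lambda_0$ consists of the sites with $x_1\in\{1-r,\dots,0\}$. It makes up a fraction $r/L$ of the torus. Starting from $\boldsymbol\tau^0=\mathbf 0$, define

$$\mathbf q^k_x=\begin{cases}\mathbf 1&\text{if }x\in\Lambda_0,\\\bar{\mathbf f}(\boldsymbol\tau^k_x)&\text{if }x\notin\Lambda_0,\end{cases}\qquad\boldsymbol\tau^{k+1}=\mathcal T(\mathbf q^k).\tag{4.2}$$

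Both maps are monotone, so $\boldsymbol\tau^k$ and $\mathbf q^k$ are non-decreasing in $k$.

**Proposition 4.1.** *There is $K<\infty$ such that $\varrho(\boldsymbol\tau^K_x)<\gamma$ for all $x\notin\Lambda_0$.*

*Proof.* The iterates depend on $x$ only through $x_1$. We may therefore take $d=1$ and replace $w$ by its first marginal, whose entries are at most $\delta$.

Consider the same recursion on $\mathbb Z$, with seed $\{x\le0\}$. The value $\mathcal T(\mathbf q)_x$ depends only on the sites within distance $r$ of $x$. On the torus, the sites $1-r,\dots,0$ and $L-r+1,\dots,L$ belong to the seed. By induction on $k$, the torus iterates therefore dominate those on $\mathbb Z$ at the sites $1,\dots,L-r$. So it suffices to show that on $\mathbb Z$, each $x\ge1$ has $\varrho(\boldsymbol\tau_x^k)<\gamma$ for some $k$.

On $\mathbb Z$, the iterates are non-increasing in $x$. They increase with $k$ to limits $\mathbf q_x$ and $\boldsymbol\tau_x$, which satisfy

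$$\boldsymbol\tau=\mathcal T(\mathbf q),\qquad\mathbf q_x\ge\bar{\mathbf f}(\boldsymbol\tau_x)\quad\text{for all }x\in\mathbb Z.$$

Far to the left, $\mathbf q_x=\mathbf 1$ and $\boldsymbol\tau_x=\mathbf a$. As $x\to+\infty$, $\mathbf q_x$ decreases to some $\mathbf q_*$, and $\boldsymbol\tau_x$ decreases to $\boldsymbol\tau_*=\boldsymbol\xi(\mathbf q_*)$. It is enough to show that $\varrho(\boldsymbol\tau_*)<\gamma$. Suppose instead that $\varrho(\boldsymbol\tau_*)\ge\gamma$.

With $\mathbf u$ as in (3.1), consider the nonnegative increments $\mathbf b_z=\boldsymbol\xi(\mathbf u_{z-1})-\boldsymbol\xi(\mathbf u_z)$. Their sum is at most $\mathbf a$, so

$$\mathbf 0\le\boldsymbol\tau_{x-1}-\boldsymbol\tau_x=\sum_jw(j)\,\mathbf b_{x-j}\le\delta\,\mathbf a.\tag{4.3}$$

We estimate the following sum in two ways. The second equality comes from (4.3) and an exchange of summations.

$$S=\sum_x\langle\mathbf q_x,\boldsymbol\tau_{x-1}-\boldsymbol\tau_x\rangle_\lambda=\sum_z\langle\mathbf u_z,\mathbf b_z\rangle_\lambda.$$

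We have $\nabla\theta(\mathbf y)=\nabla^2\xi(\mathbf y)\,\mathbf y$, and the Hessian has nonnegative entries. Integrating along the increasing segment from $\mathbf u_z$ to $\mathbf u_{z-1}$ gives $\langle\mathbf u_z,\mathbf b_z\rangle_\lambda\le\theta(\mathbf u_{z-1})-\theta(\mathbf u_z)$. Therefore

$$S\le\theta(\mathbf 1)-\theta(\mathbf q_*).\tag{4.4}$$

For a lower bound, let $\bar F(\boldsymbol\tau)=\langle\mathbf 1,\boldsymbol\tau\rangle_\lambda+(\varrho(\boldsymbol\tau)-\gamma)_+$. This function is convex, and $\bar{\mathbf f}(\boldsymbol\tau)$ is a subgradient at $\boldsymbol\tau$ with respect to $\langle\cdot,\cdot\rangle_\lambda$. Using (4.3) and $\sum_x(\mathbf q_{x-1}-\mathbf q_x)\le\mathbf 1$, we get

$$\bar F(\mathbf a)-\bar F(\boldsymbol\tau_*)\le\sum_x\langle\bar{\mathbf f}(\boldsymbol\tau_{x-1}),\boldsymbol\tau_{x-1}-\boldsymbol\tau_x\rangle_\lambda\le\sum_x\langle\mathbf q_{x-1},\boldsymbol\tau_{x-1}-\boldsymbol\tau_x\rangle_\lambda\le S+\bar a\delta.$$

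Since $\varrho(\mathbf a)=0$ and $\varrho(\boldsymbol\tau_*)\ge\gamma$, the left side equals $\gamma+\sum_s\lambda^s\int_{\tau_*^s}^{a^s}f_s$. Combined with (4.4), this gives $\gamma+\Gamma(\mathbf q_*)\le\bar a\delta$, contradicting (4.1). $\square$

For $x\notin\Lambda_0$, let $k_x$ be the first $k$ with $\varrho(\boldsymbol\tau_x^k)<\gamma$, and let $\mathbf T_x=\boldsymbol\tau_x^{k_x}$. For $x\in\Lambda_0$, let $k_x=0$. Lemma 2.1 and (2.3) give

$$\sum_s\lambda^s\Psi_s(T_x^s)\ge\sum_s\lambda^s\Psi_s(a^s)-\frac\gamma2=J-\frac{\gamma+\min\Gamma}2\qquad\text{for }x\notin\Lambda_0.\tag{4.5}$$

## 5. Lower bound part II: the algorithm

Fix finite strategies and $\gamma$ as in (4.1). We now realize the recursion (4.2) using gradients of $H_N$. An orthogonalization step makes the resulting fields exactly Gaussian at finite $N$, so no state evolution theorem is needed.

### 5.1. Construction

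We write $\mathsf b=(s,x)$ for a block and $\langle\cdot,\cdot\rangle_{\mathsf b}$ for the Euclidean inner product over its coordinates. Set

$$\Xi_{\mathsf b}(\mathbf q)=\frac{n\lambda^s}{n_s}\,\mathcal T(\mathbf q)_x^s.$$

For $i$ in block $(s,x)$, write $\tau_i^k$ for the $s$-coordinate of $\boldsymbol\tau_x^k$. The algorithm builds a path $B_i$ for each $i$, and $M_i$ denotes the strategy $M^s$ driven by $B_i$. At the start of round $k$, the path $B_i$ is known up to time $\tau_i^k$.

Initialize $m^{-1}=\hat m^{-1}=0$ and $V_{-1}=\{0\}$. Let $\Pi_k$ be the orthogonal projection onto $V_k$. For $k=0,\dots,K$, perform the following steps.

1. **Update.** Let $i$ be a spin at site $x$. If $k<k_x$, put $m_i^k=M_i(\tau_i^k)$. If $k=k_x$, draw $m_i^k$ with fresh randomness, from $\pi$ if $x\in\Lambda_0$ and by rounding $M_i$ at time $\tau_i^k$ otherwise. If $k>k_x$, put $m_i^k=m_i^{k-1}$.

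2. **Orthogonalize.** Put $\Delta^k=\Pi_{k-1}^\perp(m^k-m^{k-1})$ and $\hat m^k=\hat m^{k-1}+\Delta^k$. Let $V_k$ be spanned by $V_{k-1}$ and the restrictions of $\Delta^k$ to the individual blocks.

3. **Query.** With $\hat{\mathbf q}^k=\mathbf R(\hat m^k,\hat m^k)$, put
$$g^k=\Pi_k^\perp\big(\nabla H_N(\hat m^k)-\nabla H_N(\hat m^{k-1})\big),\qquad v^k_{\mathsf b}=\Xi_{\mathsf b}(\hat{\mathbf q}^k)-\Xi_{\mathsf b}(\hat{\mathbf q}^{k-1}).$$
Draw a fresh standard Gaussian vector $\tilde z^k$. On blocks where $v^k_{\mathsf b}>0$, put $z^k=g^k/\sqrt{v^k_{\mathsf b}}+\Pi_k\tilde z^k$. On the others, put $z^k=\tilde z^k$.

4. **Extend.** Put $B_i(\tau_i^{k+1})=B_i(\tau_i^k)+\sqrt{\tau_i^{k+1}-\tau_i^k}\;z_i^k$, and fill in the interval with a fresh Brownian bridge.

In the Ising case the output is $\sigma=m^K$. In the spherical case, $\sigma$ is obtained by rescaling each block of $m^K$ onto its sphere. Since the strategies are finite, only finitely many values of each bridge are used. The algorithm is therefore linear-time.

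### 5.2. Gaussian conditioning

Let $\mathcal F_k$ be generated by the restriction of $\nabla H_N$ to $V_k$, together with all auxiliary randomness drawn up to and including step 1 of round $k+1$. Then $m^k$, $\hat m^k$ and $V_k$ are $\mathcal F_{k-1}$-measurable. Define the Taylor remainder

$$e^k=H_N(\hat m^k)-H_N(\hat m^{k-1})-\langle\nabla H_N(\hat m^{k-1}),\Delta^k\rangle.$$

**Lemma 5.1.** *Conditionally on $\mathcal F_{k-1}$, the following hold.*

*(a) The vector $g^k$ is centered Gaussian with independent blocks, and its covariance on block $\mathsf b$ is $v^k_{\mathsf b}\Pi_k^\perp$. Consequently $z^k$ is standard Gaussian.*

*(b) The variable $e^k$ is centered Gaussian, with variance at most the right side of (1.1) evaluated at $\sigma=\sigma'=\hat m^k$.*

*Proof.* Regard the disorder as a standard Gaussian vector. For a subspace $V$, let $\mathcal L(V)$ be the span of the linear functionals $\partial_vH_N(y)$ with $y\in V$ and $v\in\mathbb R^N$. It contains $H_N(y)$ for $y\in V$, because $H_N(0)=0$.

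The spaces $V_k$ increase, and each is determined by $\mathcal F_{k-1}$. By induction on $k$, the component of the disorder orthogonal to $\mathcal L(V_{k-1})$ is still standard Gaussian given $\mathcal F_{k-1}$. It therefore suffices to treat $V_{k-1}$, $V_k$, $\hat m^{k-1}$ and $\hat m^k$ as deterministic, check that $g^k$ and $e^k$ are uncorrelated with $\mathcal L(V_{k-1})$, and compute their covariances.

Differentiating (1.1) gives

$$\mathbb E[H_N(y)\,\partial_vH_N(y')]=\sum_{\mathsf b}\Xi_{\mathsf b}(\mathbf R(y,y'))\langle y,v\rangle_{\mathsf b},\tag{5.1}$$

$$\mathbb E[\partial_uH_N(y)\,\partial_vH_N(y')]=\sum_{\mathsf b}\Xi_{\mathsf b}(\mathbf R(y,y'))\langle u,v\rangle_{\mathsf b}\qquad\text{if }\mathbf R(u,y')=0.\tag{5.2}$$

Each $V_k$ is a direct sum over blocks, so a vector orthogonal to $V_k$ has zero overlap with every element of $V_k$. In particular, for $y'\in V_{k-1}$,

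$$\mathbf R(\Delta^k,y')=0\qquad\text{and}\qquad\mathbf R(\hat m^k,y')=\mathbf R(\hat m^{k-1},y').$$

By (5.2), if $u\perp V_k$, then $\partial_uH_N(\hat m^k)-\partial_uH_N(\hat m^{k-1})$ is uncorrelated with $\partial_vH_N(y')$. Since $\mathbf R(\hat m^k,\hat m^{k-1})=\hat{\mathbf q}^{k-1}$, the same formula shows that two such differences, in directions $u,u'\perp V_k$, have covariance $\sum_{\mathsf b}v^k_{\mathsf b}\langle u,u'\rangle_{\mathsf b}$. This proves (a).

By (5.1) and (5.2), the variables $H_N(\hat m^k)-H_N(\hat m^{k-1})$ and $\partial_{\Delta^k}H_N(\hat m^{k-1})$ have the same covariance with $\partial_vH_N(y')$, namely

$$\sum_{\mathsf b}\Xi_{\mathsf b}(\mathbf R(\hat m^{k-1},y'))\langle\Delta^k,v\rangle_{\mathsf b}.$$

So $e^k$ is the component of $H_N(\hat m^k)$ orthogonal to $\mathcal L(V_{k-1})$. This proves (b). $\square$

It follows that the $B_i$ are independent Brownian motions. Moreover, the arrays $(z_i^k,m_i^k)_{k\le K}$ are independent over $i$, and within each block they share a law that does not depend on $n$. For each $i$, the sequence $(m_i^k)_k$ is a martingale. By (4.2), its second moment at round $k$ is the corresponding coordinate of $\mathbf q^k$.

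### 5.3. Energy and entropy of the output

**Lemma 5.2.** *As $n\to\infty$, we have the following convergence in $L^1$:*

$$\frac{H_N^h(\sigma)}N\to\frac1{|\Lambda|}\sum_{x\notin\Lambda_0}\sum_s\lambda^s\big[\Psi_s(T_x^s)+\mathcal C_s(T_x^s)\big].$$

*Proof.* Fix a block. By the law of large numbers, the normalized Gram matrix of the increments $m^k-m^{k-1}$ converges to a diagonal matrix. An increment whose limiting variance is zero vanishes on the block almost surely. Hence the projection of each increment onto the span of the earlier ones has norm $o(\sqrt N)$. In probability, we therefore have

$$\|\hat m^k-m^k\|=o(\sqrt N),\qquad\hat{\mathbf q}^k\to\mathbf q^k,\qquad v^k_{\mathsf b}\to\tau_i^{k+1}-\tau_i^k\quad\text{for }i\text{ in block }\mathsf b.$$

We have $\nabla H_N(0)=0$, and $\Delta^k\perp V_j$ for $j<k$. Telescoping gives

$$H_N(\hat m^K)=\sum_{k=0}^Ke^k+\sum_{0\le j<k\le K}\langle g^j,\Delta^k\rangle=\sum_{k=0}^Ke^k+\sum_{\mathsf b}\sum_{0\le j<k\le K}\sqrt{v^j_{\mathsf b}}\,\langle z^j,\Delta^k\rangle_{\mathsf b}.$$

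By Lemma 5.1(b), the first sum is $O(\sqrt N)$ in probability. By the law of large numbers, the contribution of block $\mathsf b=(s,x)$, divided by $n_s$, converges to

$$\sum_{k=0}^K\mathbb E\big[B_i(\tau_i^k)(m_i^k-m_i^{k-1})\big]=\mathbb E\big[B_i(\tau_i^K)\,m_i^K\big].$$

Here we used that later Brownian increments are independent of $m_i^{k-1}$. The last expectation is zero if $x\in\Lambda_0$. Otherwise it equals $\mathbb E[B_TM^s_T]$ with $T=T_x^s$. Likewise, the field term of the block, divided by $n_s$, converges to zero or to $h_s\mathbb EM^s_T$.

Since $\mathbf q^K=\mathbf 1$ at every site, $\|\sigma-\hat m^K\|=o(\sqrt N)$. By (3.2), we may replace $\hat m^K$ by $\sigma$. This proves convergence in probability. The bound (3.2) also shows that $H_N^h(\sigma)/N$ is bounded in $L^2$, so the convergence holds in $L^1$. $\square$

**Lemma 5.3.** *The law $\mathsf Q_N$ of $\sigma$ given the disorder satisfies*

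$$\mathbb E\,\mathrm{KL}(\mathsf Q_N\,\|\,\pi_N)\le\sum_{x\notin\Lambda_0}\sum_sn_s\,\mathcal C_s(T_x^s).$$

*Proof.* Let $\omega$ consist of the disorder, the vectors $\tilde z^k$, and the bridges. Everything computed before the draws of round $k$ is a function of $\omega$ and the spins drawn earlier. Given these, the spins drawn in round $k$ are independent, each with its rounding law or with law $\pi$. The chain rule for relative entropy gives

$$\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(m^K\mid\omega)\,\|\,\pi^{\otimes N}\big)=\sum_{x\notin\Lambda_0}\sum_sn_s\,\mathcal C_s(T_x^s).$$

By convexity, averaging over the $\tilde z^k$ and the bridges can only decrease the left side. In the spherical case, blockwise rescaling sends $\pi^{\otimes N}$ to $\pi_N$, and so it cannot increase relative entropy either. $\square$

### 5.4. Conclusion of proofs for main results

Given $\eta>0$, use Corollary 2.4 to choose finite strategies with $J\ge\mathscr P_*-\eta/2$. Take $\gamma=\bar a\delta-\min\Gamma+\eta$. Lemmas 5.2 and 5.3, together with (4.5), give

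$$\liminf_{n\to\infty}\frac1N\Big(\mathbb EH_N^h(\sigma)-\mathbb E\,\mathrm{KL}(\mathsf Q_N\,\|\,\pi_N)\Big)\ge\Big(1-\frac rL\Big)\mathscr P_*-\frac{\bar a\delta}2-\eta.\tag{5.3}$$

*Proof of Theorem 1.2.* We have the identity

$$\mathrm{KL}(\mathsf Q_N\,\|\,G_N)=\log Z_N-\int H_N^h\,d\mathsf Q_N+\mathrm{KL}(\mathsf Q_N\,\|\,\pi_N).\tag{5.4}$$

Take expectations, and apply Proposition 1.1 and (5.3). $\square$

*Proof of Theorem 1.3.* Run the algorithm for the model $(\beta^2\xi,\beta h)$. By Lemma 5.2, $H_N^h(\sigma)/N$ converges in $L^1$ to a constant $E$. Relative entropy is nonnegative and $\mathscr P_*(\beta)\le\beta\,\mathrm{GS}$, so (5.3) gives

$$E\ge\frac{\mathscr P_*(\beta)}\beta-\frac rL\,\mathrm{GS}-\frac{\beta\bar a\delta}2-\frac\eta\beta.$$

We saw in Section 3 that $\mathscr P_*(\beta)/\beta\to\mathrm{GS}$. Choose $\beta$ large, and then $c$ and $\eta$ small, so that $E>\mathrm{GS}-\varepsilon$. Proposition 1.1 then gives the first claim.

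In the Ising case, $\mathscr P_*(\beta)/\beta\ge\mathrm{GS}-(\log2)/\beta$. The choice $\beta=\sqrt{2\log2/(\bar a\delta)}$ gives the second claim. $\square$

**Remark 5.4** (A constructive proof of the Parisi lower bound). The derivation of (5.3) does not use Theorem A. Consider one species of Ising spins with only even $p$, so that $\xi$ is convex on $[-1,1]$. By Jensen's inequality, (1.1) is at least $N\xi(\sigma\cdot\sigma'/N)$, with equality when $\sigma=\sigma'$. Gaussian interpolation then shows that the base model on $N$ spins has expected free energy at least that of the coupled model.

The free energy of the base model converges by [GT02]. By (5.3) and the nonnegativity of (5.4), its limit is at least $(1-r/L)\mathscr P_*-\bar a\delta/2$. Take the uniform window, let $L\to\infty$, and then let $r\to\infty$. This recovers Talagrand's lower bound [Ta06] without the cavity method, the Ghirlanda–Guerra identities, or ultrametricity.
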